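\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{dfn}{Definition}
\newtheorem{exa}{Example}
\newtheorem{rem}{Remark}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\hn{\widehat\nabla}
\def\hH{\widehat H}
\def\hT{\widehat T}
\def\hrho{\widehat\rho}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cO{\mathcal O}
\def\cU{\mathcal U}
\def\heat{(\partial_t-\Delta)}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title[Uniqueness of tangent flows]{Uniqueness of tangent flows for Lagrangian and symplectic mean curvature flows of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the generalized Lagrangian mean curvature flow of a closed surface in an almost K\"ahler four-manifold with an Einstein connection, and suppose that the initial mean curvature form is exact. We prove that the tangent flow at every singular point is unique. It is a finite union of Lagrangian planes, which may have any multiplicities and may meet along lines. The result covers zero Maslov class surfaces in Calabi--Yau surfaces, monotone surfaces in $\C P^2$ and exact surfaces in cotangent bundles. We prove uniqueness also for the mean curvature flow of symplectic surfaces in K\"ahler--Einstein surfaces. The main new estimate holds in every dimension: the local $L^1$ norm of the mean curvature of the rescaled Lagrangian flow is integrable in time.
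\end{abstract}

\maketitle

\section{Introduction}

Thomas and Yau \cite{ty} proposed to find special Lagrangian submanifolds by the mean curvature flow. With a view to the Lagrangian isotopy problem in cotangent bundles, Smoczyk and Wang \cite{sw} extended the flow to every almost K\"ahler manifold that carries an Einstein connection. The main obstacle to both applications is the formation of singularities. Neves \cite{n2} showed that they occur in every Hamiltonian isotopy class of embedded Lagrangians in a Calabi--Yau surface, and Joyce's program \cite{j} asks for a way to continue the flow through them. For this one needs to know the shape of a singularity. The first approximation to that shape is a tangent flow, a limit of parabolic rescalings. Compactness provides such limits only along subsequences, and different subsequences might give different limits.

In this article we show that this does not happen for surfaces with exact mean curvature form.

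Let $(N,\omega,g,J)$ be a connected almost K\"ahler manifold. Following \cite{sw}, a connection $\hn$ with $\hn g=0$ and $\hn J=0$ is \emph{Einstein} if its Ricci form $\hrho$ is a functional multiple of $\omega$. A Lagrangian immersion has the generalized mean curvature form $\hH=\sum_k\langle\hn e_k,Je_k\rangle$, where $(e_k)$ is an orthonormal tangent frame. The generalized Lagrangian mean curvature flow is
\begin{equation}\label{flow}
\frac{\partial F}{\partial t}=J\hH^\sharp,\qquad F:M\times[0,T)\to N .
\end{equation}
If $N$ is K\"ahler--Einstein and $\hn$ is the Levi-Civita connection, this is the ordinary mean curvature flow.

Throughout, $M$ is closed, $T<\infty$, the surfaces or submanifolds $M_t=F(M,t)$ are immersed, and they stay in a compact subset of $N$. We embed a neighbourhood of that subset isometrically in some $\R^d$. For $x_0\in N$ the rescaled flow is
\begin{equation}\label{rescaled}
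M^\tau=\frac{M_t-x_0}{\sqrt{T-t}},\qquad \tau=-\log(T-t).
\end{equation}
Area is always counted with the multiplicity of the immersion.

\begin{thm}\label{thmL}
Let $N$ be an almost K\"ahler four-manifold with an Einstein connection, and let $M_t$ be a Lagrangian solution of \eqref{flow} such that $\hH$ is exact on $M_0$. Then for every $x_0\in N$ there are Lagrangian planes $P_1,\dots,P_l\subset T_{x_0}N$, $l\ge0$, and positive integers $k_1,\dots,k_l$ such that the area measure of $M^\tau$ converges to
\[
\sum_{i=1}^l k_i\,\cH^2\llcorner P_i\qquad\text{as }\tau\to\infty .
\]
In particular the tangent flow at $(x_0,T)$ is unique: at all negative times it equals this union of planes.
\end{thm}

For Calabi--Yau surfaces the hypothesis says that the Maslov class vanishes. In that case it is known that each tangent flow is a union of planes. This is due to Chen and Li \cite{cl2} for almost calibrated flows, and to Neves \cite{n1}, who also showed that the set of Lagrangian angles does not depend on the subsequence. Lotay, Schulze and Sz\'ekelyhidi \cite{lss} proved uniqueness for rational Lagrangians when one tangent flow consists of two transverse planes of multiplicity one. This is the starting point of the analysis of neck pinches in \cite{lss,sz}. Li and Sz\'ekelyhidi \cite{ls} obtained uniqueness results for special Lagrangian cones of multiplicity one that are smooth away from the origin. The uniqueness theorems for compact, cylindrical and asymptotically conical tangent flows \cite{sc,cm,cs} also assume multiplicity one.

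Theorem \ref{thmL} assumes nothing about the tangent flow. To our knowledge it is the first uniqueness theorem for this flow that allows higher multiplicity or planes that meet along a line. It needs neither rationality nor a bound on the oscillation of the Lagrangian angle.

Our method also applies to the flow of symplectic surfaces studied by Chen and Li \cite{cl1} and by Wang \cite{w}.

\begin{thm}\label{thmS}
Let $N$ be a K\"ahler--Einstein surface and let $M_t$ be a mean curvature flow whose initial surface is symplectic. Then for every $x_0\in N$ the area measure of $M^\tau$ converges, as $\tau\to\infty$, to that of a finite union of planes with positive integer multiplicities. In particular every tangent flow is unique.
\end{thm}

Both theorems rest on an estimate that is valid in all dimensions. For Lagrangians it reads as follows.

\begin{thm}\label{thmH}
Let $N$ be an almost K\"ahler manifold of dimension $2n\ge4$ with an Einstein connection, and let $M_t$ be a Lagrangian solution of \eqref{flow} such that $\hH$ is exact on $M_0$. Then for all $x_0\in N$ and $R>0$ the mean curvature of $M^\tau$ satisfies
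\[
\int^\infty\!\!\int_{M^\tau\cap B_R}|H|\,dA\,d\tau<\infty .
\]
\end{thm}

The monotonicity formula gives this with $|H|^2$ in place of $|H|$. That would allow $|H|\sim1/\tau$, and hence a slow rotation of the planes through an infinite angle. The usual remedy is a \L ojasiewicz inequality, obtained by writing the flow as a graph over its limit. With higher multiplicity there is no such graph.

Our strategy is different. The form $\hH$ is the differential of a bounded function that solves a heat equation up to lower order terms. We show that any such function has a gradient that is integrable in the sense of Theorem \ref{thmH}. The proof uses the monotonicity of the mean difference $\iint|w(p)-w(p')|$, and Brownian motion along the flow. The first ingredient is modelled on the use of ordered sums by Hendrickx and Tsitsiklis \cite{ht} to bound the total variation of solutions of finite consensus systems.

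For surfaces we then follow the power sums of the slopes of the sheets, as one would for a complex curve. Each tangent plane is complex for some orthogonal complex structure, and we let the complex structure vary from point to point. The resulting errors are exactly of the kind that the $L^1$ estimate controls.

\begin{rem}
The proof gives no rate of convergence. For $n\ge3$ we obtain Theorem \ref{thmH}, but not the uniqueness of tangent flows.
\end{rem}

The paper is arranged as follows. In \S\ref{sec2} we collect the monotonicity formula and the evolution equations that we need. In \S\ref{sec3} we prove the $L^1$ estimate. In \S\ref{sec4} we study the rescaled flow of surfaces and prove the three theorems. In \S\ref{sec5} we list flows to which Theorem \ref{thmL} applies.

\section{The mean curvature form and the Gauss map along the flow}\label{sec2}

\subsection{The monotonicity formula and the heat kernel}

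On a Lagrangian, $J\hH^\sharp$ differs from the mean curvature vector in $N$ by a normal vector that is linear in the torsion $\hT$ of $\hn$ \cite[Definition 3 and Lemma 3]{sw}. Hence all our flows, viewed in $\R^d$, satisfy
\begin{equation}\label{forced}
\partial_tF=H+W,\qquad W\perp M_t,\quad |W|\le\Lambda,
\end{equation}
where $H$ is the Euclidean mean curvature vector. In this subsection and in \S\ref{sec3}, $F$ is any solution of \eqref{forced} and $n=\dim M$. We take $x_0=0$.

For $y\in\R^d$ and $t<t_1$ let
\[
\Phi_{y,t_1}(x,t)=(4\pi(t_1-t))^{-n/2}e^{-|x-y|^2/4(t_1-t)},\qquad V=H+\frac{(x-y)^\perp}{2(t_1-t)} .
\]
Huisken's formula \cite{h}, with the contribution of $W$ included, is
\[
\frac d{dt}\int w\,\Phi_{y,t_1}\,dA=\int\Big(\heat w-w|V|^2-w\langle W,V\rangle\Big)\Phi_{y,t_1}\,dA .
\]
So for $w\ge0$ the measures $d\mu_t=e^{\Lambda^2(t_1-t)/2}\,\Phi_{y,t_1}\,dA_t$ on $M$ satisfy
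\begin{equation}\label{mono}
\frac d{dt}\int w\,d\mu_t\le\int\heat w\,d\mu_t-\frac12\int w|V|^2\,d\mu_t .
\end{equation}
From now on $\mu_t$ and $V$ refer to the centre $(y,t_1)=(0,T)$.

For $s<t$ let $K(p,t;\cdot,s)$ be the heat kernel on $M$. This is the probability density with
\[
w(p,t)=\int K(p,t;q,s)\,w(q,s)\,dA_s(q)\qquad\text{whenever }\heat w=0 .
\]

\begin{lem}\label{basic}
There is a constant $C$ such that:
\begin{enumerate}
\item[(a)] $\operatorname{area}(M_t\cap B_r(y))\le Cr^n$ for all $y,r,t$;
\item[(b)] $\mu_t(M)$ is nonincreasing and $\int_0^T\!\int|V|^2\,d\mu_t\,dt\le C$;
\item[(c)] $K(p,t;q,s)\le C\,\Phi_{F(p,t),t}(F(q,s),s)$;
\item[(d)] $\big(\int K(p,t;q,s)\,d\mu_t(p)\big)\,dA_s(q)\le d\mu_s(q)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (b), and for (a) with $r\le1$, use \eqref{mono} with $w=1$ and the centres $(0,T)$ and $(y,t+r^2)$. The total area is bounded, which gives (a) for $r\geq 1$.

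Let $w$ solve the heat equation with arbitrary nonnegative data at time $s$. Then \eqref{mono} with centre $(0,T)$ gives (d). With centre $(F(p,t),t)$ it gives (c), because the weighted integral of $w$ has a limit at time $t$ that is at least $w(p,t)$.
\end{proof}

\subsection{The generalized mean curvature form}

Let $M_t$ be a Lagrangian solution of \eqref{flow} with $n\ge2$. Up to a constant factor, $\hrho$ is the curvature of the line bundle $\Lambda^n_\C TN$, so it is closed. If $\hrho=f\omega$, then $df\wedge\omega=0$, and therefore $f$ is a constant $\kappa$.

Consider the $1$-form $\mathfrak h=\sum_k\langle\hn e_k,Je_k\rangle$ on $M\times[0,T)$. It is the connection form of $F^*\Lambda^n_\C TN$ in the unit section $e_1\wedge\dots\wedge e_n$, so
\begin{equation}\label{curv}
d\mathfrak h=-F^*\hrho=-\kappa F^*\omega .
\end{equation}
Its spatial part is $\hH$. To find its time component, use
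\[
\hn_t\partial_kF=\hn_k(J\hH^\sharp)+\hT(J\hH^\sharp,\partial_kF),
\]
together with $\hn J=0$ and the fact that $\hn$ differs from the Levi-Civita connection by a tensor. This gives
\begin{equation}\label{hform}
\mathfrak h=\hH+\big(\dv\hH+\hH(\xi)\big)\,dt ,
\end{equation}
where $\xi$ is a smooth, uniformly bounded tangent vector field determined by the torsion.

\begin{lem}\label{potential}
If $\hH$ is exact on $M_0$, then $\hH=d\vartheta$ for a bounded smooth function $\vartheta$ on $M\times[0,T)$ with
\[
\heat\vartheta=\langle\xi,\nabla\vartheta\rangle+\kappa\vartheta .
\]
Moreover $\int_0^T\!\int|\hH|^2\,d\mu_t\,dt<\infty$.
\end{lem}

\begin{proof}
Put $\pi_0=\dv\hH+\hH(\xi)$. By \eqref{curv} and \eqref{hform}, $\partial_t\hH=d\pi_0+\kappa\hH$. If $\hH=d\vartheta_0$ at $t=0$, set
\[
\vartheta=e^{\kappa t}\Big(\vartheta_0+\int_0^te^{-\kappa s}\pi_0\,ds\Big).
\]
Then $d\vartheta=\hH$ on each time slice, and the stated equation holds. The maximum principle bounds $\vartheta$. Hence $\heat\vartheta^2\le C-|\nabla\vartheta|^2$, and \eqref{mono} gives the last assertion.
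\end{proof}

\subsection{The self-dual Gauss map}

Let $\dim N=4$ and $\dim M=2$, with both oriented. Choose a positive orthonormal frame of $TN$ near $x_0$. It identifies the tangent spaces of $N$ with $\R^4=T_{x_0}N\subset\R^d$.

The positively oriented orthogonal complex structures on $\R^4$ form a sphere $\{J_u:u\in S^2\}$. The K\"ahler form of $J_u$ is $\sum_a u_a\omega_a$, where $\omega_1,\omega_2,\omega_3$ is the standard basis of self-dual forms. An oriented plane $P$ is a complex line, with its complex orientation, for exactly one $J_u$, namely for $u_a=\omega_a(P)$. We write $u=u(P)$. Applied to the tangent planes of $M_t$, this defines the \emph{self-dual Gauss map} $u$ near $x_0$.

\begin{dfn}\label{adm}
A solution of \eqref{forced} contained in $N$ is \emph{admissible at $x_0$} if there is a neighbourhood $\cO$ of $x_0$ such that on $F^{-1}(\cO)$
\[
|\heat u|\le C(1+|\nabla u|^2),\qquad |H|\le C(1+|\nabla u|),
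\]
and
\[
\int_0^T\!\!\int_{M_t\cap\cO}|\nabla u|^2\,d\mu_t\,dt<\infty .
\]
\end{dfn}

\begin{lem}\label{areadm}
The flows in Theorem \ref{thmL}, with $M$ oriented, and the flows in Theorem \ref{thmS} are admissible at every point.
\end{lem}

\begin{proof}
\emph{Lagrangian case.} Take a unitary frame. Then $\omega_1=\omega$, and $\Omega=\omega_2+i\omega_3$ is a local unit section of the canonical bundle, with $\hn\Omega=i\alpha\otimes\Omega$ for a smooth real $1$-form $\alpha$. We have $u=(0,\cos\theta,\sin\theta)$, where $\Omega(e_1,e_2)=e^{i\theta}$. Differentiating this identity gives $d\theta=\mathfrak h+F^*\alpha$ on spacetime.

Therefore $|\nabla u|$, $|\hH|$ and $|H|$ differ by bounded amounts. Since $\dv(F^*\alpha)=O(1+|H|)$, equation \eqref{hform} gives $|\heat\theta|\le C(1+|\hH|)$. The energy is finite by Lemma \ref{potential}.

\emph{Symplectic case.} Let $e_1,\dots,e_4$ be an adapted positive frame. Let $A=(h^\alpha_{jk})$ and $H_N$ be the second fundamental form and the mean curvature vector in $N$. Then
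\begin{align*}
\nabla_k(e_1\wedge e_2)&=A_{k1}\wedge e_2+e_1\wedge A_{k2},\\
\nabla_t(e_1\wedge e_2)&=\nabla_1^\perp H_N\wedge e_2+e_1\wedge\nabla_2^\perp H_N .
\end{align*}
By the Codazzi equation, $(\nabla_t-\Delta)(e_1\wedge e_2)$ is a linear combination of $e_1\wedge e_2$ and $e_3\wedge e_4$, plus a bounded curvature term. These two bivectors have the same self-dual part. Let $\mathbf u$ be that part, normalized to unit length. Since $|\mathbf u|=1$, it follows that
\[
(\nabla_t-\Delta)\mathbf u=|\nabla\mathbf u|^2\,\mathbf u+O(1).
\]
The components of $\nabla_k\mathbf u$ are $h^3_{k2}+h^4_{k1}$ and $h^4_{k2}-h^3_{k1}$. Both components of $H_N$ are sums or differences of two of these, so $|H_N|\le2|\nabla\mathbf u|$. The map $u$ is $\mathbf u$ written in a smooth local frame. This proves the two pointwise bounds.

By \cite{cl1,w}, the function $\eta=\omega(e_1,e_2)$ satisfies
\[
\heat\eta=\eta\big(|\nabla\mathbf u|^2+\kappa'(1-\eta^2)\big)
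\]
for a constant $\kappa'$. Thus $\eta\ge c>0$ on $[0,T)$, and $\heat(1-\eta)\le C-c|\nabla\mathbf u|^2$. Now \eqref{mono} shows that the energy is finite.
\end{proof}

\section{An $L^1$ estimate for the heat equation along the flow}\label{sec3}

This section proves the following result, in any dimension and codimension.

\begin{pro}\label{L1}
Let $F$ solve \eqref{forced}. Let $w$ be a bounded smooth function on $M\times[0,T)$ such that $h=\heat w$ satisfies $\int_0^T\!\int|h|\,d\mu_t\,dt<\infty$. Then for every $R>0$
\[
\int_0^T(T-t)^{-\frac{n+1}2}\int_{M_t\cap B_{R\sqrt{T-t}}}|\nabla w|\,dA\,dt<\infty .
\]
\end{pro}

\subsection{The mean difference}

For a bounded function $w$ and a finite measure $\mu$ on $M$ put
\[
G(w,\mu)=\iint|w(p)-w(p')|\,d\mu(p)\,d\mu(p') .
\]
Averaging decreases $G$. The next lemma shows that, outside a small set, the decrease controls the mean deviation \emph{linearly}.

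\begin{lem}\label{gini}
Let $\mu^0,\mu^1$ be finite measures on $M$, and let $k\ge0$ be a kernel with
\[
\int k(p,q)\,d\mu^0(q)=1,\qquad \int k(p,q)\,d\mu^1(p)\le1 .
\]
For a bounded function $w$ put
\[
v(p)=\int k(p,\cdot)\,w\,d\mu^0,\qquad a(p)=\int k(p,\cdot)\,|w-v(p)|\,d\mu^0 .
\]
Then $\delta=G(w,\mu^0)-G(v,\mu^1)\ge0$. If $a(p)\ge A$ and $k(p,\cdot)\le C_1$ for all $p$ in a set $S$, then
\[
A\,\mu^1(S)^2\le4C_1\,\mu^0(M)\,\delta .
\]
\end{lem}

\begin{proof}
Given $p$ and $p'$, let $U$ and $U'$ be the values of $w$ at two independent random points with laws $k(p,\cdot)\mu^0$ and $k(p',\cdot)\mu^0$. Their means are $v=v(p)$ and $v'=v(p')$. Put
\[
\Gamma(p,p')=\E|U-U'|-|v-v'|\ge0 .
\]
The second condition on $k$ gives $\iint\E|U-U'|\,d\mu^1d\mu^1\le G(w,\mu^0)$. Hence
\[
\iint\Gamma\,d\mu^1d\mu^1\le\delta .
\]

Suppose that $v\ge v'$. Then $\Gamma=2\,\E(U'-U)_+$. On the event $\{U'\ge v\}$ we have $(U'-U)_+\ge(v-U)_+$, and $2\,\E(v-U)_+=a(p)$. By independence, $\Gamma\ge a(p)\,\P(U'\ge v)$. In the same way, $\Gamma\ge a(p')\,\P(U\le v')$.

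For $p,p'\in S$, in either order, it follows that
\[
2\Gamma(p,p')\ge\frac A{C_1}\int k(p,q)k(p',q)\Big(1_{\{w(q)\ge\max(v,v')\}}+1_{\{w(q)\le\min(v,v')\}}\Big)d\mu^0(q).
\]
Let $g_+(q)$ and $g_-(q)$ be the integrals of $k(\cdot,q)\,d\mu^1$ over $S\cap\{v\le w(q)\}$ and over $S\cap\{v\ge w(q)\}$. Integration over $S\times S$ gives
\[
2\delta\ge\frac A{C_1}\int(g_+^2+g_-^2)\,d\mu^0\ge\frac A{2C_1\mu^0(M)}\Big(\int(g_++g_-)\,d\mu^0\Big)^2 .
\]
The last integral is at least $\mu^1(S)$.
\end{proof}

\subsection{Proof of Proposition \ref{L1}}

We use only standard facts about diffusions and continuous martingales, for which see \cite{ry}.

\smallskip
\emph{Step 1. Summable quantities.}
Since $\heat w^2=2wh-2|\nabla w|^2$, inequality \eqref{mono} gives $\int_0^T\!\int|\nabla w|^2d\mu_t\,dt<\infty$. For large $j$ let $t_j=T-4^{-j}$ and
\[
h_j=\int_{t_j}^{t_{j+2}}\!\!\int\big(|h|+|\nabla w|^2\big)\,d\mu_t\,dt,\qquad \ell_j=\mu_{t_j}(M)-\mu_{t_{j+2}}(M).
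\]
Both sequences are summable.

Apply Lemma \ref{gini} to the function $w(\cdot,t_j)$, with $\mu^0=\mu_{t_j}$, $\mu^1=\mu_{t_{j+2}}$ and
\[
k(p,\cdot)\,\mu^0=K(p,t_{j+2};\cdot,t_j)\,dA .
\]
Its hypotheses hold by Lemma \ref{basic}(d). Denote the resulting quantities by $v$, $a$ and $\delta_j$. Duhamel's formula and Lemma \ref{basic}(d) give $\int|w(\cdot,t_{j+2})-v|\,d\mu^1\le h_j$. With $G_j=G(w(\cdot,t_j),\mu_{t_j})$ we obtain
\[
0\le\delta_j\le G_j-G_{j+2}+Ch_j .
\]
So $\delta_j$ is summable too.

Rescale parabolically by $2^j$ about $(0,T)$. The times $t_j,t_{j+1},t_{j+2}$ become $-1,-\frac14,-\frac1{16}$. The numbers $h_j,\ell_j,\delta_j$ and the constants in Lemma \ref{basic} do not change. It suffices to prove
\begin{equation}\label{claim}
\int_{-1}^{-1/4}\!\!\int_{M_t\cap B_R}|\nabla w|\,dA\,dt\le C\big(\delta_j+h_j+\ell_j+2^{-j}\big)
\end{equation}
with $C$ independent of $j$. Let $\varepsilon>0$. It will be fixed in Step 5, independently of $j$.

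\smallskip
\emph{Step 2. Good starting points.}
By Lemma \ref{basic}(a) there is $R'=R'(\varepsilon)$ such that the part of $M_{-1/16}$ outside $B_{R'}$ has $\mu^1$-measure at most $\varepsilon$. Let $F(p,-\frac1{16})\in B_{R'}$. Lemma \ref{basic}(c) bounds the kernel $K(p,-\frac1{16};\cdot,-1)$ by a multiple of $e^{-4|x-F(p)|^2/15}$. The density of $\mu^0$ is at least a positive multiple of $e^{-|x|^2/4}$. Since $\frac4{15}>\frac14$, we get $k(p,\cdot)\le C_1(R')$.

Put $A=4C_1\mu^0(M)\,\varepsilon^{-2}(\delta_j+2^{-j})$. Lemma \ref{gini} shows that the set $D=\{a\le A\}$ satisfies
\begin{equation}\label{goodset}
\mu^1(M\setminus D)\le2\varepsilon .
\end{equation}

\smallskip
\emph{Step 3. Two martingales.}
Put $s_1=\frac{15}{16}$ and $t(s)=-\frac1{16}-s$. Let $X_s$, $0\le s\le s_1$, be the diffusion on $M$ whose generator at time $s$ is the Laplacian of $M_{t(s)}$. Its transition density is $K$. Write $\E_p$ for the expectation when $X_0=p$. Write $\P$ and $\E$ for the finite path measure with initial distribution $\mu^1$ and its integral. Functions are evaluated at $(X_s,t(s))$.

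By It\^o's formula,
\[
Y_s=w(X_s,t(s))+\int_0^sh\,ds'
\]
is a martingale with $d\langle Y\rangle=2|\nabla w|^2ds$. In particular $Y_0=v(p)+\E_p\int_0^{s_1}h\,ds$, and so
\[
\E_p|Y_{s_1}-Y_0|\le a(p)+2\,\E_p\int_0^{s_1}|h|\,ds .
\]
Define
\[
Z_s=\int_0^s1_{\{\nabla w\ne0\}}|\nabla w|^{-1}\,dY .
\]
This is a continuous martingale with $d\langle Z\rangle\le2\,ds$ and $d\langle Y,Z\rangle=2|\nabla w|\,ds$. Let $\sigma$ be the first time at which $|Z|=L$, where $L$ is chosen in Step 4, and let $\sigma=\infty$ if there is no such time. Optional stopping gives
\[
2\,\E_p\int_0^{\sigma\wedge s_1}|\nabla w|\,ds=\E_p\big[(Y_{s_1}-Y_0)\,Z_{\sigma\wedge s_1}\big]\le L\,\E_p|Y_{s_1}-Y_0| .
\]
Integrating over $p\in D$ and using Lemma \ref{basic}(d), we find
\begin{equation}\label{stopped}
\E\Big[1_D(X_0)\int_0^{\sigma\wedge s_1}|\nabla w|\,ds\Big]\le CL\,(A+h_j).
\end{equation}

\smallskip
\emph{Step 4. The stopped paths have small density.}
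Fix $s\in[\frac3{16},s_1]$. For $i\ge0$ let $I_i=[s-2^{-i}s,\;s-2^{-i-1}s]$. Let $E_i$ be the event that, somewhere on $I_i$, the process $Z$ differs from its value at the left endpoint by at least $c_0L\,2^{-i/4}$, where $c_0=1-2^{-1/4}$. These thresholds add up to $L$, so
\[
\{\sigma\le s\}\subset\bigcup_iE_i .
\]
On $I_i$ the quadratic variation of $Z$ grows by at most $2^{-i}$. The exponential martingale inequality therefore gives $\P(E_i)\le C\exp(-c_0^2L^2\,2^{i/2}/2)$.

The event $E_i$ is determined by the path up to the right endpoint of $I_i$. From there to time $s$, the transition density is at most $C\,2^{in/2}$ by Lemma \ref{basic}(c). The Markov property yields
\begin{equation}\label{density}
\P(\sigma\le s,\ X_s\in\cdot\,)\le C\sum_{i\ge0}2^{in/2}e^{-c_0^2L^22^{i/2}/2}\;dA\le\varepsilon\,dA
\end{equation}
for a suitable $L=L(\varepsilon)$.

\smallskip
\emph{Step 5. Conclusion.}
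Let $t=t(s)\in[-1,-\frac14]$, so that $s\in[\frac3{16},s_1]$. By Lemma \ref{basic}(d), the measure $\nu_t=\mu_t-\P(X_s\in\cdot\,)$ satisfies
\[
0\le\nu_t\le\mu_t,\qquad \nu_t(M)\le\ell_j .
\]
The transition density over the time $s\geq\frac3{16}$ is uniformly bounded. So \eqref{goodset} and \eqref{density} give
\[
\mu_t\le\P(X_0\in D,\ \sigma>s,\ X_s\in\cdot\,)+\nu_t+C_0\,\varepsilon\,dA ,
\]
where $C_0$ is independent of $\varepsilon$ and $j$.

On $M_t\cap B_R$ we have $\mu_t\ge c\,dA$ with $c=c(R)>0$. Choose $\varepsilon=c/2C_0$. Then on $M_t\cap B_R$
\[
\tfrac c2\,dA\le\P(X_0\in D,\ \sigma>s,\ X_s\in\cdot\,)+\nu_t .
\]
Multiply by $|\nabla w|$ and integrate in space and time. The first term on the right is bounded by \eqref{stopped}. The second is at most
\[
\int_{-1}^{-1/4}\!\!\int(1+|\nabla w|^2)\,d\nu_t\,dt\le\ell_j+h_j .
\]
This proves \eqref{claim} and the proposition. \qed

\section{Uniqueness of tangent flows}\label{sec4}

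The aim of this section is the following criterion.

\begin{pro}\label{criterion}
If a flow of closed oriented surfaces is admissible at $x_0$, then the area measure of $M^\tau$ converges as $\tau\to\infty$. The limit is $\sum_i k_i\cH^2\llcorner P_i$, with finitely many planes $P_i\subset T_{x_0}N$ and positive integers $k_i$. Each $P_i$ has an orientation for which $u(P_i)$ is a limit of values of the self-dual Gauss map.
\end{pro}

\subsection{The rescaled flow}

Until \S\ref{mainproofs} the flow is admissible at $x_0=0$, and all geometric quantities refer to $M^\tau$. In the parametrization inherited from $F$,
\[
\partial_\tau x=H+\frac x2+O(e^{-\tau/2}),\qquad \partial_\tau dA=\big(1-|H|^2+O(e^{-\tau/2}|H|)\big)\,dA .
\]
On each fixed ball $B_R$ and for large $\tau$, admissibility gives
\begin{equation}\label{resc}
|(\partial_\tau-\Delta)u|\le C(e^{-\tau}+|\nabla u|^2),\qquad |H|\le C(e^{-\tau/2}+|\nabla u|).
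\end{equation}

Extend $J_u$ to a skew endomorphism of $\R^d$ that vanishes on $(\R^4)^\perp$. On $M^\tau\cap B_R$, the point $x$ lies within $O(e^{-\tau/2})$ of $\R^4$. The tangent plane lies within $O(e^{-\tau/2})$ of a $J_u$-complex line in $\R^4$. Put
\[
\cE_R(\tau)=e^{-\tau/2}+\int_{M^\tau\cap B_R}\big(|\nabla u|+|\nabla u|^2+|x^\perp|^2\big)\,dA .
\]

\begin{lem}\label{integrable}
For every $R$, $\int^\infty\cE_R\,d\tau<\infty$.
\end{lem}

\begin{proof}
The term $|\nabla u|^2$ is integrable by admissibility. Hence so is $|H|^2$, by \eqref{resc}. Lemma \ref{basic}(b) gives the integrability of $|H+x^\perp/2|^2$, and therefore of $|x^\perp|^2$.

For the term $|\nabla u|$, return to the original scale. Let $\zeta$ be a cutoff function supported in $\cO$ and equal to $1$ near $x_0$. The function $\heat(\zeta\circ F)$ is bounded, so the functions $w=(\zeta\circ F)\,u_a$ satisfy $|\heat w|\le C(1+|\nabla u|^2)\,1_{F^{-1}(\cO)}$. Proposition \ref{L1} applies to them, and its conclusion for $n=2$ is the integrability we need.
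\end{proof}

For a function $\varphi(x,u)$ we write $D\varphi$ for the differential in $x$. Unmarked integrals are taken over $M^\tau$.

\begin{lem}\label{identities}
Let $\varphi\in C_c^\infty(B_R\times S^2)$. With constants depending on $\varphi$ and $R$,
\begin{gather}
\frac d{d\tau}\int\varphi=\frac12\int\big(2\varphi+D\varphi(x)\big)+O(\cE_R),\label{id1}\\
\int\big(2\varphi+D\varphi(x^\top)\big)=O(\cE_R),\qquad\int D\varphi(J_ux^\top)=O(\cE_R).\label{id2}
\end{gather}
\end{lem}

\begin{proof}
Extend $\varphi$ smoothly to $u\in\R^3$ and differentiate under the integral. Apart from the main term in \eqref{id1}, the only term not bounded directly by \eqref{resc} is $\int\partial_u\varphi\cdot\Delta u$. After integration by parts it is $O\big(\int_{B_R}(|\nabla u|+|\nabla u|^2)\big)$.

For \eqref{id2}, apply the first variation formula $\int\dv X=-\int\langle H,X\rangle$ to $X=\varphi\,x$ and to $X=\varphi\,J_ux$. The right-hand side, and all terms in which a derivative falls on $u$, are $O(\cE_R)$. The tangential trace of the skew map $J_u$ vanishes. Finally $(J_ux)^\top=J_ux^\top+O(e^{-\tau/2})$.
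\end{proof}

Since $x=x^\top+x^\perp$, these identities imply
\begin{equation}\label{slow}
\Big|\frac d{d\tau}\int\varphi\Big|\le C\big(\cE_R+\sqrt{\cE_R}\big).
\end{equation}
The square root need not be integrable. We will remove it for suitably chosen $\varphi$.

\subsection{Subsequential limits}

Let $\cG$ be the Grassmannian of oriented planes in $\R^4$, and let $-P$ denote $P$ with the opposite orientation. For $x\in\R^4\setminus\{0\}$ let $\Pi(x,u)\in\cG$ be the $J_u$-complex line through $x$. We extend $\Pi$ to points near $\R^4\setminus\{0\}$ by orthogonal projection onto $\R^4$.

Let $\lambda_\tau$ be the image of the area measure of $M^\tau$ under the map $(x,u)$. For a finite measure $m$ on $\cG$ put
\[
\lambda^m=\int_\cG(\cH^2\llcorner P)\times\delta_{u(P)}\;dm(P).
\]

Write $r=|x|$. Fix a smooth function $\beta(r)$ that is positive exactly on $(1,4)$, monotone near $1$ and near $4$, and has $2\pi\int\beta\,r\,dr=1$. For large $\tau$ define a measure $m_\tau$ on $\cG$ by
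\[
m_\tau(f)=\int\beta(r)\,f(\Pi(x,u)).
\]
These measures have bounded mass and depend continuously on $\tau$.

\begin{lem}\label{limits}
Every sequence $\tau_j\to\infty$ has a subsequence along which $m_{\tau_j}\to m$ and $\lambda_{\tau_j}\to\lambda^m$. The measure $m$ has finite support, and $m(\{P,-P\})$ is a positive integer for every $P\in\supp m$.
\end{lem}

\begin{proof}
By Lemma \ref{integrable} and a diagonal argument, there are $\tau_j'\in[\tau_j,\tau_j+1]$ with $\cE_R(\tau_j')\to0$ for every $R$. By \eqref{slow}, the sequences $\lambda_{\tau_j}$ and $\lambda_{\tau_j'}$ have the same limits. So we may assume that $\tau_j=\tau_j'$.

By Lemma \ref{basic}(a), a subsequence converges to a Radon measure $\lambda$ on $\R^4\times S^2$. Passing to the limit in \eqref{id2} gives
\[
\int\big(2\varphi+D\varphi(x)\big)\,d\lambda=0,\qquad\int D\varphi(J_ux)\,d\lambda=0 .
\]
Thus $\lambda$ is homogeneous of degree two under dilations of $x$, and it is invariant under $x\mapsto e^{sJ_u}x$. In particular it gives no mass to $\{x=0\}$. The dilations and rotations generate a free proper action of $\C^*$ on $(\R^4\setminus\{0\})\times S^2$, with quotient map $\Pi$. Hence $\lambda=\lambda^m$ for some $m$. The normalization of $\beta$ gives $m_{\tau_j}\to m$.

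The varifolds $M^{\tau_j}$ have locally bounded mass, and $\int_{B_R}|H|\to0$. By Allard's compactness theorem \cite{a}, the limit $\int\cH^2\llcorner P\,dm(P)$ of their area measures is the weight of an integral varifold. So its density $\Theta$ is a positive integer almost everywhere. By dominated convergence,
\[
\Theta(x)=m(\{Q:x\in Q\}).
\]
Fix $P\in\cG$. For different lines $\R x\subset P$, the sets $\{Q\ne\pm P:x\in Q\}$ are disjoint. Hence all but countably many of them are $m$-null, and $\Theta(x)=m(\{P,-P\})$ for almost every $x\in P$. It follows that $m(\{P,-P\})$ is a positive integer for $m$-almost every $P$. Since $m$ is finite, the lemma follows.
\end{proof}

\subsection{Holomorphic moments}

From now on $\cE=\cE_5$. For a smooth function $f:\cG\to\C$ put $\psi=f\circ\Pi$. Then
\begin{equation}\label{homog}
D\psi(x)=D\psi(J_ux)=0 .
\end{equation}
We call $f$ \emph{holomorphic} on an open set $\cU\subset\cG$ if $D\psi(J_uv)=i\,D\psi(v)$ for all $v$ at all points of $\Pi^{-1}(\cU)$. This means that for each fixed $u$, the function $f$ is holomorphic on the part of $\cU$ that consists of $J_u$-complex lines. The dependence on $u$ is only required to be smooth.

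Let $b(r)$ be smooth and supported in $[1,4]$. Apply \eqref{id2} to $\varphi=b\,\psi$, cut off away from $\R^4$; the cutoff has no effect on $M^\tau$ for large $\tau$. Add $i$ times the second identity to the first. Using \eqref{homog} and
\[
|x^\top|^2=r^2-|x^\perp|^2,\qquad\langle x,J_ux^\top\rangle=O(e^{-\tau/2}),
\]
we obtain
\begin{equation}\label{star}
\int(2b+rb')\,\psi=\int b\,\Big(D\psi(x^\perp)+i\,D\psi(J_ux^\perp)\Big)+O(\cE).
\end{equation}
The integrand on the right vanishes wherever $f$ is holomorphic. The next lemma controls the area of the remaining region.

\begin{lem}\label{badarea}
There is $\varepsilon_0\in(0,1)$ with the following property. If $\chi:\cG\to[0,1]$ is smooth, $\tau$ is large and $m_\tau(\supp\chi)\le\varepsilon_0$, then
\[
m_\tau(\chi^2)\le C_\chi\,\cE(\tau).
\]
\end{lem}

\begin{proof}
We write $\chi$ also for $\chi\circ\Pi$. Fix a smooth function $\gamma(r)\ge0$ supported in $[2,3]$ with $\int\gamma^2r\,dr=\int\beta\,r\,dr$, and set
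\[
b(r)=r^{-2}\int_0^r(\beta-\gamma^2)\,s\,ds .
\]
Then $b$ is supported in $[1,4]$ and $2b+rb'=\beta-\gamma^2$. Also $|b|\le C\beta$, because $\beta$ is monotone near the endpoints. So \eqref{star} with $f=\chi^2$ gives
\[
m_\tau(\chi^2)-\int\gamma^2\chi^2\le C_\chi\int\beta\,\chi\,|x^\perp|+C_\chi\cE\le\frac12m_\tau(\chi^2)+C_\chi\cE .
\]
That is,
\begin{equation}\label{hardy}
m_\tau(\chi^2)\le2\int\gamma^2\chi^2+C_\chi\cE .
\end{equation}

Next, on $M^\tau\cap\{1\le r\le4\}$ we have
\begin{equation}\label{gradchi}
|\nabla\chi|\le C_\chi\big(|x^\perp|+|\nabla u|+e^{-\tau/2}\big).
\end{equation}
This is clear where $|x^\perp|\ge\frac12$. Elsewhere, $x^\top$ and $J_ux^\top$ form an orthogonal basis of the tangent plane, up to $O(e^{-\tau/2})$, and their lengths are at least $\frac12$. By \eqref{homog}, $D\chi$ is $O(|x^\perp|)$ on both vectors. This proves \eqref{gradchi}.

The Michael--Simon inequality \cite{ms} for surfaces states that
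\[
\int g^2\le C\Big(\int|\nabla g|+|H||g|\Big)^2
\]
for compactly supported $g$. Take $g=\gamma\chi$. By \eqref{gradchi}, \eqref{resc} and the area bound,
\[
\int\gamma^2\chi^2\le C_\chi\cE+C\Big(\int|\gamma'|\,\chi\Big)^2\le C_\chi\cE+C_2\,m_\tau(\supp\chi)\,m_\tau(\chi^2).
\]
The last step uses the Cauchy--Schwarz inequality and the positive lower bound for $\beta$ on $[2,3]$. The constant $C_2\geq1$ does not depend on $\chi$. With $\varepsilon_0=1/(4C_2)$, the lemma follows from \eqref{hardy}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
Let $m_*$ be a subsequential limit of $m_\tau$. We show that $m_\tau\to m_*$.

The set $S=\supp m_*\cup(-\supp m_*)$ is finite by Lemma \ref{limits}. For $P\in S$ and $u$ near $u(P)$, choose $J_u$-complex linear coordinates $z_u^1,z_u^2$ on $\R^4$ that depend smoothly on $u$, with $P=\{z^2_{u(P)}=0\}$. Then $u$ and the slope $\mathsf s=z_u^2/z_u^1$ are coordinates on $\cG$ near $P$. Choose open neighbourhoods $\cU_P$ of the points of $S$ whose closures are disjoint and lie in these charts. We may arrange that their union $\cU$ is invariant under $Q\mapsto-Q$.

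Let $\mathcal F$ be the set of smooth functions on $\cG$ that are holomorphic on $\cU$. Any choice of polynomials in $(u,\mathsf s)$, one on each $\cU_P$, extends to an element of $\mathcal F$. Such polynomials can take prescribed values at finitely many distinct points. Consequently:
\begin{equation}\label{separate}
\begin{gathered}
\text{two measures with finite support in $\cU$}\\
\text{that agree on $\mathcal F$ are equal.}
\end{gathered}
\end{equation}

Choose a smooth $\chi:\cG\to[0,1]$ that vanishes near $S$ and equals $1$ outside $\cU$. Let $d$ be a metric for weak convergence on a compact set of measures containing all $m_\tau$. Since $m_*(\supp\chi)=0$, for all small $\rho>0$
\begin{equation}\label{near}
d(m,m_*)\le\rho\quad\Longrightarrow\quad m(\supp\chi)\le\varepsilon_0 .
\end{equation}

Let $f\in\mathcal F$, and let $\tau$ be a large time with $d(m_\tau,m_*)\le\rho$. Combine \eqref{id1} for $\varphi=\beta\psi$ with \eqref{star} for $b=\beta$. The function $f$ is holomorphic wherever $\chi<1$. Therefore Lemma \ref{badarea} gives
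\begin{equation}\label{key}
\Big|\frac d{d\tau}m_\tau(f)\Big|\le C\int\beta\,\chi\,|x^\perp|+C\cE\le C\,m_\tau(\chi^2)+C\cE\le C_f\,\cE(\tau).
\end{equation}

Suppose that $m_\tau$ does not converge to $m_*$. Then there is a small $\rho$ such that $d(m_\tau,m_*)>\rho$ at arbitrarily late times. Take $\tau_j\to\infty$ with $m_{\tau_j}\to m_*$, and let $\tau_j'>\tau_j$ be the first later time at which $d(m_\tau,m_*)=\rho$. Along a subsequence, $m_{\tau_j'}\to m'$, where $m'$ is as in Lemma \ref{limits} and $d(m',m_*)=\rho$.

The support of $m'$ lies in $\cU$. Indeed, if it contained a plane $Q\notin\cU$, then $\chi(\pm Q)=1$ and $m'(\supp\chi)\ge m'(\{Q,-Q\})\ge1$, contrary to \eqref{near}.

On the other hand, \eqref{key} and Lemma \ref{integrable} give, for each $f\in\mathcal F$,
\[
|m'(f)-m_*(f)|\le\limsup_{j\to\infty}\,C_f\int_{\tau_j}^\infty\cE\,d\tau=0 .
\]
By \eqref{separate}, $m'=m_*$. This contradicts $d(m',m_*)=\rho$.

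Hence $m_\tau\to m_*$, and Lemma \ref{limits} shows that $\lambda_\tau\to\lambda^{m_*}$. Projecting to the variable $x$ gives the convergence of the area measures. Projecting to the variable $u$ gives the last assertion.
\end{proof}

\begin{rem}
The integrality of the limit is essential in this argument. It makes $\supp m_*$ finite, so that there are nonconstant holomorphic functions near it. The static situation is similar. Tangent cones are unique for complex curves, and more generally for two-dimensional area minimizing integral currents \cite{wh}, but not for arbitrary positive closed currents \cite{ki}.
\end{rem}

\subsection{Proofs of the main theorems}\label{mainproofs}

\begin{proof}[Proof of Theorem \ref{thmH}]
The function $\vartheta$ of Lemma \ref{potential} is bounded, and $|\heat\vartheta|\le C(1+|\hH|^2)$. So Proposition \ref{L1} applies to $\vartheta$. On $M_t$ we have $|H|\le|\nabla\vartheta|+C$. By Lemma \ref{basic}(a), the constant contributes at most $C\int_0^T(T-t)^{-1/2}dt$. The change of variables \eqref{rescaled} turns the resulting estimate into the stated one.
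\end{proof}

\begin{proof}[Proof of Theorem \ref{thmL}]
Suppose first that $M$ is oriented. The flow is admissible at $x_0$ by Lemma \ref{areadm}, so Proposition \ref{criterion} gives the convergence. The component $u_1=\omega(e_1,e_2)$ vanishes on $M_t$. Hence it vanishes on the limit planes, which are therefore Lagrangian.

If $M$ is not orientable, apply this to its orientation cover. The area measures are doubled, so those of $M^\tau$ converge as well. The multiplicities are integers by Allard's theorem, applied to $M^\tau$ itself as in Lemma \ref{limits}.

Finally, the parabolic rescaling of the flow by a factor $\lambda$ about $(x_0,T)$ has the time slice $\sqrt{-s}\,M^\tau$ at time $s<0$, where $\tau=\log(\lambda^2/|s|)$. The limit of $M^\tau$ is a cone. So as $\lambda\to\infty$ these slices converge to that same cone for every $s<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmS}]
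The surface is oriented by $\omega$. Apply Lemma \ref{areadm} and Proposition \ref{criterion}, and conclude as in the previous proof.
\end{proof}

\begin{rem}
Exactness of $\hH$ enters the proof of Theorem \ref{thmL} only through the bound $\int_0^T\!\int|\hH|^2d\mu_t\,dt<\infty$. Thus any Lagrangian solution of \eqref{flow} with $n=2$, whatever its Maslov class, has a unique tangent flow at each point where this integral is finite.
\end{rem}

\section{Examples of flows with exact mean curvature form}\label{sec5}

\begin{exa}
Let $N$ be a compact Calabi--Yau surface or $\C^2$, with the Levi-Civita connection. Then $\hH=d\theta$, where $\theta$ is the Lagrangian angle. So Theorem \ref{thmL} applies to every closed immersed Lagrangian of zero Maslov class. This includes all almost calibrated surfaces, and the singular flows that Neves \cite{n2} constructs in the Hamiltonian isotopy class of a special Lagrangian.
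\end{exa}

\begin{exa}
Let $N=\C P^2$ with the Fubini--Study metric. By the formula of Cieliebak and Goldstein \cite{cg}, the mean curvature form of a monotone Lagrangian integrates to zero over the boundary of every disc. As $N$ is simply connected, the form is exact. So the flow of every monotone Lagrangian torus has unique tangent flows at its first singular time.
\end{exa}

\begin{exa}
Let $N$ be a compact K\"ahler surface with a nowhere vanishing holomorphic volume form. The metric need not be Ricci-flat. Behrndt's flow \cite{b} is then of the form \eqref{flow} by \cite[Example 2]{sw}, and $\hH$ is the differential of the Lagrangian angle. Theorem \ref{thmL} applies whenever the Maslov class vanishes.
\end{exa}

\begin{exa}
Let $N=T^*\Sigma$ for a closed Riemannian surface $\Sigma$, with its canonical almost K\"ahler structure and connection. Smoczyk, Tsui and Wang \cite{stw} showed that this connection is Ricci-flat and that $\hH=d\theta$. A closed embedded exact Lagrangian has zero Maslov class by the theorem of Kragh and Abouzaid \cite{kr}, so $\hH$ is exact on it.

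The flow also stays in a compact set for finite time. Indeed, let $p$ be the fibre coordinate. The torsion is $O(|p|)$ and the $\hn$-Hessian of $|p|^2$ is bounded, so $\heat|p|^2\le C(1+|p|^2)$. Hence Theorem \ref{thmL} applies to the flow of every closed embedded exact Lagrangian surface in $T^*\Sigma$.
\end{exa}

\end{document}
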